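\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bW}{\mathbb W}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\allowdisplaybreaks

\title{A dichotomy for entangled constraint satisfaction with constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the entangled constraint satisfaction problems of all finite templates with constants. If the template has bounded width, then the problem is solvable in polynomial time. Otherwise, it is undecidable in each of the standard models of entanglement. The domain is arbitrary, no commutativity gadget is assumed, and binary constraints may be oracular or not. The proof rests on the way that a binary relation lifts to pairs of incompatible functions on a quantum set. Without constants, we exhibit an NP-complete template whose entangled problem is solvable in polynomial time, and we show that no algorithm can tell the easy templates from the undecidable ones.
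\end{abstract}

\maketitle

This paper determines which constraint satisfaction problems with constants remain decidable when the variables may take quantum measurements as values. Such a problem is specified by a \emph{template}, that is, a finite set with finitely many relations on it. An \emph{instance} consists of finitely many variables and finitely many constraints, each of which applies one of these relations to a tuple of variables. Bulatov \cite{Bulatov} and Zhuk \cite{Zhuk} proved that the classical problem of every template is in P or NP-complete. Their proofs concern templates \emph{with constants}, in which every singleton is one of the relations; classically, the general case reduces to this one \cite{BJK}. To have constants is to allow an instance to prescribe the values of some of its variables, as in precoloring extension and list coloring.

The entangled problem asks whether two separated players who share an entangled state can convince a referee, with certainty, that an instance has a solution. A \emph{measurement} on a nonzero Hilbert space $H$ with values in a finite set $A$ is a family $F=(F_a)_{a\in A}$ of projections that sum to $1$. There are two conventions for when measurements satisfy a constraint. The oracular convention requires them to commute \cite{ABSZ}, and the convention of quantum graph homomorphisms does not \cite{MR}. We accommodate both, by declaring each relation of a template to be \emph{oracular} or, if it is binary, possibly \emph{plain}.

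\begin{definition*}
A solution of an instance on $H$ assigns a measurement $F^x$ on $H$ to each variable $x$ so that, for each constraint $R(x_1,\dots,x_k)$,
\[F^{x_1}_{a_1}\cdots F^{x_k}_{a_k}=0\qquad\text{whenever }(a_1,\dots,a_k)\notin R,\]
and so that $F^{x_1},\dots,F^{x_k}$ commute if $R$ is oracular. A solution is classical if $\dim H=1$.
\end{definition*}

\noindent Finite-dimensional solutions correspond to perfect finite-dimensional strategies for the associated synchronous game \cite{ABSZ,MR}. A perfect strategy in the limiting model or in the commuting-operator model yields a solution on some Hilbert space \cite{PSSTW}.

Whether entangled constraint satisfaction obeys a dichotomy theorem is a central question of the subject \cite{Culf}. The known easy cases are the templates of \emph{bounded width}, whose classical problem is solved by checking local consistency. For these, entanglement gives no advantage \cite{Ciardo1,BZ}, and Ciardo recently showed that it gives an advantage for every other template \cite{Ciardo2}. Undecidability is known for linear equations modulo $2$ \cite{Slofstra}, for classes of Boolean templates and of NP-complete templates \cite{AKS,CM}, for odd cycles \cite{CJM}, for several families of graphs from association schemes \cite{CHJKM}, and for complete graphs \cite{CDVZ,Culf,KN}. Most of these proofs use a \emph{commutativity gadget} \cite{Ji}, an instance that forces two measurements to commute and does not otherwise constrain them. Such gadgets do not always exist \cite{CDVZ}, and both the gadgets and the arguments that avoid them have been found one family of templates at a time.

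We answer the question for all templates with constants. Recall that disjoint sets $Y$ and $N$ are \emph{effectively inseparable} if, from indices of disjoint recursively enumerable sets $Y'\supseteq Y$ and $N'\supseteq N$, one can compute an element outside $Y'\cup N'$. In that case, no decidable set contains $Y$ and avoids $N$.

\begin{definition*}
A template is hard if the set of instances that have a finite-dimensional solution and the set of instances that have no solution on any Hilbert space are effectively inseparable.
\end{definition*}

\begin{theorem*}
Let $\bA$ be a template with constants. If $\bA$ has bounded width, then every instance that has a solution has a classical solution, and this can be decided in polynomial time. Otherwise, $\bA$ is hard.
\end{theorem*}

\noindent The new assertion is the last one. It implies undecidability in all three models at once. The problem is RE-complete in the finite-dimensional model, where it is recursively enumerable, and it is coRE-complete in the commuting-operator model, where its complement is recursively enumerable \cite{NPA}. The theorem applies to the templates of unbounded width that are classically tractable, as well as to those that are NP-complete. In particular, it classifies the quantum precoloring extension problem and the quantum list homomorphism problem of every digraph, under either convention.

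Our starting point is an idea from the work of Kornell, Lindenhovius and Mislove on quantum posets \cite{KLM}. Two functions $F$ and $G$ on a quantum set need not be compatible, so there may be no pair $(F,G)$ that could belong to a relation $S$ on their codomain. These authors compare $F$ and $G$ nonetheless, by the inequality $G\circ F^\dagger\leq S$. This comparison respects composites, adjoints and intersections of relations, and that is why an order on the codomain orders all of the functions into it \cite[Lemma 4.1, Proposition A.6]{KLM}. We apply it to the relations of a template in place of an order. Every relation that can be built by these three operations is then enforced by a gadget, whether or not anything commutes.

The main work is to show that this small supply of relations is enough. The classical theory of bounded width \cite{BK,Zhuk2} uses polymorphisms, and so it implicitly uses arbitrary gadgets, which may fail for measurements. We rebuild that theory from the three operations and from tree-shaped instances alone. We find that either local consistency produces a classical solution, or some quotient of a subset of the domain or of a relation carries one of two explicit obstructions. Each obstruction supplies a commutativity gadget for that quotient, and linear equations modulo a prime can then be encoded there.

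The hypothesis on constants cannot be removed, and no other decidable condition can take the place of bounded width for arbitrary templates.

\begin{theorem*}
There is a template of unbounded width whose classical problem is NP-complete and whose entangled problem is in P in every model. Moreover, the set of templates whose entangled problem is in P in every model and the set of hard templates are effectively inseparable.
\end{theorem*}

\noindent We do not determine whether the entangled problem of every template without constants is either in P or undecidable. We also consider only perfect strategies, and we make no claim about a constant gap in the winning probability.

\section{Related measurements}
We begin with the lifting of binary relations to measurements, and we then define the relations to which it will be applied. For relations $S\subseteq U\times V$ and $S'\subseteq V\times W$, we write $SS'\subseteq U\times W$ for the composite and $S^\dagger$ for the converse. The image of $B\subseteq U$ under $S$ is $B+S$, and the identity relation on $B$ is $\Delta_B$. A relation is \emph{full} if it is the whole product, and it is \emph{subdirect} if it projects onto each factor. For a measurement $F$, we write $F_B=\sum_{b\in B}F_b$.

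\begin{definition}
Let $F$ and $G$ be measurements on $H$ with values in $U$ and $V$, and let $S\subseteq U\times V$. We write $F\mathrel{S}G$ if $F_uG_v=0$ for all $(u,v)\notin S$.
\end{definition}

If $H$ is finite-dimensional, then $F$ and $G$ are functions on the quantum set whose only atom is $H$, and this is the inequality $G\circ F^\dagger\leq S$; see \cite[Example 8.4]{KLM}. We verify the properties that we need for arbitrary $H$.

\begin{lemma}\label{lem:calculus}
Assume that $F\mathrel{S}G$. Then,
\begin{itemize}
\item[(a)] $G\mathrel{S^\dagger}F$, and $S\neq\emptyset$;
\item[(b)] $F\mathrel{S'}G$ implies $F\mathrel{(S\cap S')}G$;
\item[(c)] $G\mathrel{S'}K$ implies $F\mathrel{(SS')}K$;
\item[(d)] $F_B\leq G_{B+S}$ for all $B\subseteq U$;
\item[(e)] if $S$ is the graph of a function $f$, then $G_v=F_{f^{-1}(v)}$ for all $v\in V$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), take adjoints, and note that $\sum_{u,v}F_uG_v=1$. Claim (b) is immediate. For (c), every term of $F_uK_w=\sum_vF_uG_vK_w$ vanishes unless $(u,w)\in SS'$. For (d), we have $F_B=\sum_vF_BG_v=F_BG_{B+S}$. For (e), we have $F_{f^{-1}(v)}\leq G_v$ by (d), and both sides sum to $1$.
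\end{proof}

Until the end of Section \ref{sec:consistency}, we fix a template $\bA$ with constants on a set $A$. We may assume that its relations are nonempty. The \emph{basic sorts} are the set $A$ and the oracular relations of $\bA$, each regarded as a set of tuples.

\begin{definition}
The \emph{definable} relations between basic sorts form the smallest family that is closed under composites, converses and intersections and that contains the identity relations, the full relations, the plain relations of $\bA$, and the graphs of the coordinate projections $R\to A$ for oracular $R$.

A \emph{sort} is a set $U/\theta$, where $U$ is a nonempty subset of a basic sort and $\theta$ is a definable relation that is an equivalence relation on $U$. A relation between two sorts is definable if its preimage is definable. A subset $B$ of a sort is definable if $\Delta_B$ is definable.
\end{definition}

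There are finitely many sorts. The definable relations between sorts again include the identity relations and the full relations, and they are closed under the three operations. If $B$ and $S$ are definable, then so is $B+S$, because $\Delta_{B+S}$ is the intersection of $S^\dagger\Delta_BS$ with the identity. Since $\bA$ has constants, every singleton in $A$ is definable. Hence, so is every singleton in a basic sort, by intersecting preimages under the coordinate projections, and so is every singleton in any sort.

We regard each nonempty definable subset of a sort, and each quotient of a sort by a definable equivalence relation, as a sort. The inclusion and quotient maps are definable. A sort is \emph{simple} if it has exactly two definable equivalence relations. Every sort with at least two elements has a simple quotient.

\begin{definition}
A \emph{tree} is a finite tree with a sort $W_v$ and a definable \emph{list} $L_v\subseteq W_v$ at each vertex $v$, and with a definable relation on each edge. A \emph{realization} chooses an element of each list so that all of the edge relations hold. A relation $T\subseteq W^n$ is \emph{tree-definable} if it is the set of restrictions of the realizations of some tree to $n$ distinct vertices of sort $W$.
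\end{definition}

We freely use three operations that preserve tree-definability. We may project away a coordinate. We may restrict a coordinate to a definable set, and in particular, we may fix its value. We may also take the coordinatewise image under a definable relation, by attaching a new leaf to each distinguished vertex.

\begin{lemma}\label{lem:star}
Unary and binary tree-definable relations are definable. If $T\subseteq W^3$ is tree-definable, then there are a sort $Z$ and definable relations $S_1,S_2,S_3\subseteq Z\times W$ such that
\[T=\bigcup_{z\in Z}(z+S_1)\times(z+S_2)\times(z+S_3).\]
\end{lemma}
\begin{proof}
A leaf that is not distinguished may be deleted, after intersecting the list of its neighbor with the image of its own list. When no such leaves remain, the tree is a point, a path, or a union of three possibly trivial paths out of one vertex. Along each path, we compose the edge relations and the relations $\Delta_{L_v}$.
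\end{proof}

\section{Gadgets}
We show that every definable relation is enforced by an instance, and that a commutativity gadget for a single sort can be enough to make $\bA$ hard. We allow constraints of the form $x=y$, since they can be removed by identifying variables.

We first recall the classical facts that we need. A template has \emph{bounded width} if, for some $k$, an instance has a classical solution whenever it has a nonempty family of partial classical solutions that is closed under restriction and in which each member on fewer than $k$ variables extends to any further variable. A relation is \emph{pp-definable} in a template if it can be defined from the relations of the template by equality, conjunction and existential quantification. A template $\bW$ on $W$ \emph{pp-constructs} a template $\bB$ on $B$ if there are maps $\alpha\colon B\to W^k$ and $\beta\colon W^k\to B$ and, for each relation $R\subseteq B^r$ of $\bB$, a relation $R'\subseteq(W^k)^r$ that is pp-definable in $\bW$ and satisfies $\alpha(R)\subseteq R'$ and $\beta(R')\subseteq R$. This notion is transitive \cite{BOP}. Let $\Lin_p$ be the template on $\ZZ/p\ZZ$ with the oracular relations $x+y=z$ and $x=1$.

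\begin{theorem}[\cite{BK,KKVW,BOP}; see \cite{BKW}]\label{thm:classical}
A template has unbounded width if and only if it pp-constructs $\Lin_p$ for some prime $p$. If a template with constants has bounded width, then its relations are preserved by operations $v$ and $w$ that satisfy
\[v(y,x,x)=v(x,y,x)=v(x,x,y)=w(y,x,x,x)=\dots=w(x,x,x,y).\]
\end{theorem}

A \emph{register} of sort $A$ is a variable. A register of sort $R$, for oracular $R$, is a tuple of variables under the constraint $R$. In a solution, it carries the joint measurement of these variables, which has values in $R$. A register of sort $U/\theta$ is a register of the underlying basic sort. If its measurement $F$ satisfies $F_U=1$, then we say that it carries the measurement $(F_w)_{w\in U/\theta}$.

\begin{lemma}\label{lem:gadget}
Let $S\subseteq W\times W'$ be definable. Then, there is an instance with two distinguished registers, of sorts $W$ and $W'$, such that
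\begin{itemize}
\item[(1)] in every solution, they carry measurements $F$ and $G$ with $F\mathrel{S}G$;
\item[(2)] any representatives of a pair in $S$ extend to a classical solution.
\end{itemize}
\end{lemma}
\begin{proof}
Replacing $S$ by its preimage, we may assume that the sorts are basic. Identity relations and coordinate projections are enforced by equalities, a plain relation is enforced by one constraint, and a full relation needs none. For a converse, we exchange the registers. For an intersection, we glue two instances along both registers. For a composite, we glue two instances along a middle register. These operations clearly preserve (2), and they preserve (1) by Lemma \ref{lem:calculus}.
\end{proof}

\begin{definition}
Let $W$ be a sort. We say that $\bA$ \emph{simulates} $T\subseteq W^n$ if there is an instance, called a \emph{gadget} for $T$, with $n$ distinguished registers of sort $W$ such that
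\begin{itemize}
\item[(1)] in every solution, they carry commuting measurements with values in $W$ whose joint measurement is supported on $T$;
\item[(2)] any representatives of a tuple in $T$ extend to a classical solution.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:reduction}
Let $W$ be a sort, let $T\subseteq W^3$, and let $\bW$ be the template that consists of $T$ and the singletons of $W$. If $\bA$ simulates $T$ and $W^2$, and $\bW$ has unbounded width, then $\bA$ is hard and has unbounded width.
\end{proposition}
\begin{proof}
The singletons of $W$ and equality on $W$ are simulated by Lemmas \ref{lem:gadget} and \ref{lem:calculus}. Given a pp-definition in $\bW$, take a register for each of its variables, a gadget for each of its atoms, and a gadget for $W^2$ on each pair of registers. In a solution, all of these registers carry commuting measurements, whose joint measurement is supported on the assignments that satisfy every atom. Thus, $\bA$ simulates every relation that is pp-definable in $\bW$.

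By Theorem \ref{thm:classical}, $\bW$ pp-constructs some $\Lin_p$, with data $k$, $\alpha$, $\beta$ and $R'$ as above. Given an instance $X$ of $\Lin_p$, we form an instance $X'$ of $\bA$. Each variable is replaced by $k$ registers under a gadget for $W^k$, and each constraint $R$ is replaced by a gadget for $R'$. Given a solution of $X'$, we apply $\beta$ to the joint measurement of the $k$ registers of each variable, and we obtain a solution of $X$.

Conversely, assume that $X$ has a solution on $H$. Fix a representative of each element of $W$. To the registers of a variable $x$, we assign the representatives of $\alpha(a)$, where $a$ is the outcome of $F^x$. For each gadget and each possible outcome of the joint measurement of the corresponding variables of $X$, we fix a classical solution of the gadget that extends these values. This defines measurements for the remaining variables. Within each gadget, all of the measurements are functions of a single measurement, and every outcome is a classical solution. Hence, $X'$ has a solution on $H$.

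The map $X\mapsto X'$ is computable, and $\Lin_p$ is hard by Theorem \ref{thm:linear}. Therefore, $\bA$ is hard. Finally, in dimension one, the gadgets are pp-definitions of the preimages of the relations of $\bW$. So $\bA$ pp-constructs $\bW$ and hence $\Lin_p$, and it has unbounded width.
\end{proof}

\section{Obstructions}
We isolate two configurations and show that each of them makes $\bA$ hard.

\begin{definition}
A \emph{Latin obstruction} is a tree-definable relation $T\subseteq W^3$, with $|W|\geq2$, such that any values of any two coordinates extend to exactly one triple in $T$. A \emph{Boolean obstruction} is a two-element sort $W=\{0,1\}$ such that $W^2\setminus\{(1,1)\}$ is definable and $W^3\setminus\{(0,0,0)\}$ is tree-definable. We call $\bA$ \emph{unobstructed} if it has neither.
\end{definition}

\begin{proposition}\label{prop:obstructed}
If $\bA$ has an obstruction, then it is hard and has unbounded width.
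\end{proposition}
\begin{proof}
In both cases, we verify the hypotheses of Proposition \ref{prop:reduction}.

Let $T$ be a Latin obstruction, and apply Lemma \ref{lem:star}. Shrinking $Z$, we may assume that all of the sets $z+S_i$ are nonempty. Two triples of $T$ never differ in exactly one coordinate, so each $S_i$ is then the graph of a function. Join a register of sort $Z$ to three registers of sort $W$ by the instances of Lemma \ref{lem:gadget}. By Lemma \ref{lem:calculus}(e), the three measurements are functions of one measurement, so this is a gadget for $T$. If we no longer distinguish the third register, then it is a gadget for $W^2$.

Suppose that $v$ and $w$ as in Theorem \ref{thm:classical} preserve $T$ and the singletons. The relation $T$ is the graph of a quasigroup operation $*$. Fix $u\in W$, and put $x\cdot y=(x/u)*(u\backslash y)$, where $/$ and $\backslash$ are the two divisions. This is a quasigroup operation with identity element $e=u*u$. Its graph is pp-definable in $\bW$, so $v$ and $w$ are homomorphisms for it. For $x\in W$ and $a=v(x,e,e)$, we compute that
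\[x=v(x,x,x)=(a\cdot a)\cdot a,\qquad x=w(x,x,x,x)=((a\cdot a)\cdot a)\cdot a=x\cdot a.\]
Thus, $a=e$ and $x=e$, contradicting $|W|\geq 2$. So $\bW$ has unbounded width.

Now, let $W$ be a Boolean obstruction, and let $T=\{(1,0,0),(0,1,0),(0,0,1)\}$. Apply Lemma \ref{lem:star} to $W^3\setminus\{(0,0,0)\}$, and join four registers as before. In addition, enforce $W^2\setminus\{(1,1)\}$ on each pair of registers of sort $W$. Consider a solution, with measurement $F$ on $Z$ and measurements $G^1,G^2,G^3$ on $W$. The projections $G^i_1$ are pairwise orthogonal, so the $G^i$ commute. The sets $Z_i=0+S_i^\dagger$ have empty intersection, and $G^i_0\leq F_{Z_i}$ by Lemma \ref{lem:calculus}(d). Hence, $G^1_0G^2_0G^3_0\leq F_{Z_1}F_{Z_2}F_{Z_3}=0$, and we have a gadget for $T$.

Following Ji \cite{Ji}, we glue gadgets for $T(x,a,b)$, $T(y,a,c)$ and $T(b,c,d)$. Every classical value of $(x,y)$ extends. In any solution, $G^a_1$, $G^b_1$ and $G^c_1$ are pairwise orthogonal, so $G^x_0=G^a_1+G^b_1$ commutes with $G^y_0=G^a_1+G^c_1$. Thus, $\bA$ simulates $W^2$. Finally, an operation $v$ as in Theorem \ref{thm:classical} would map the three triples of $T$ to a constant triple, so $\bW$ has unbounded width.
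\end{proof}

\section{Absorption}
We define absorption in terms of trees and use it to describe the relations on simple sorts. Our definition imitates the characterization of absorbing subalgebras by Barto and Kazda \cite{BKazda}. Lemmas \ref{lem:center} and \ref{lem:simple} are analogues of results about centers and simple algebras in \cite{BK,Zhuk2}. Those results do not apply here, because our notion of absorption need not be witnessed by any operation.

\begin{definition}
Let $B$ be a definable subset of a sort $W$. A tree-definable relation $T\subseteq W^n$ is \emph{$B$-essential} if it is disjoint from $B^n$ but contains, for each $i$, a tuple whose entries other than the $i$-th are all in $B$. We say that $B$ \emph{absorbs} $W$ if the arities of the $B$-essential relations are bounded. We call $W$ \emph{absorption-free} if no nonempty proper subset absorbs it.
\end{definition}

From a $B$-essential relation, we obtain one of any smaller positive arity by restricting some coordinates to $B$ and projecting them away.

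\begin{lemma}\label{lem:image}
Let $S\subseteq W\times W'$ be definable and subdirect. If $B$ absorbs $W$, then $B+S$ absorbs $W'$. In particular, every quotient of an absorption-free sort is absorption-free.
\end{lemma}
\begin{proof}
The coordinatewise image of a $(B+S)$-essential relation under $S^\dagger$ is $B$-essential. For the second claim, let $S$ be the converse of the quotient map.
\end{proof}

\begin{lemma}\label{lem:blocks}
There is a number $N$ with the following property. Let $V_1,\dots,V_N$ be disjoint sets of vertices of a tree, with union $V$, and let $B_v$ absorb $W_v$ for each $v\in V$. Assume that, for each $i$, some realization lies in $B_v$ at every $v\in V\setminus V_i$. Then, some realization lies in $B_v$ at every $v\in V$.
\end{lemma}
\begin{proof}
Otherwise, let $M\subseteq V$ be minimal such that no realization lies in $B_v$ at every $v\in M$. It meets each $V_i$, so $|M|\geq N$. Fix a pair $(B,W)$ that occurs in $M$, distinguish the vertices $v\in M$ with $(B_v,W_v)=(B,W)$, and restrict every other $v\in M$ to $B_v$. By minimality, the resulting relation is $B$-essential. Since there are finitely many such pairs, $|M|$ is bounded in terms of $\bA$, and any larger $N$ will do.
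\end{proof}

\begin{definition}
Let $D$ be a nonempty proper subset of a sort $W$, not assumed to be definable. A \emph{$D$-clause} is a tree-definable relation $T\subsetneq W^n$ that contains every tuple with an entry in $D$. We call $D$ \emph{disjunctive} if there are $D$-clauses of arbitrarily large arity.
\end{definition}

If we fix some coordinates of a $D$-clause to their values in an omitted tuple, then we obtain a $D$-clause on the remaining coordinates.

\begin{lemma}\label{lem:center}
Let $W$ be a sort with no disjunctive subset, and let $S\subseteq U\times W$ be a definable relation with $u+S\neq\emptyset$ for all $u\in U$. Then, the center $C=\{u\in U:u+S=W\}$ absorbs $U$.
\end{lemma}
\begin{proof}
The set $C=\bigcap_{w\in W}(w+S^\dagger)$ is definable. Let $T\subseteq U^n$ be $C$-essential. Call a sequence $(E_1,\dots,E_n)$ of subsets of $W$ \emph{feasible} if some $t\in T$ satisfies $E_i\subseteq t_i+S$ for all $i$. Then, $(W,\dots,W)$ is infeasible. For each $i$, choose $t\in T$ whose entries other than $t_i$ are in $C$, and choose $d_i\in t_i+S$. Every sequence with $E_i\subseteq\{d_i\}$ for some $i$ is feasible.

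Choose an infeasible sequence that minimizes $\sum_i|E_i\setminus\{d_i\}|$, and choose $e_i\in E_i\setminus\{d_i\}$ for each $i$. Let $T'$ be the set of those $w\in W^n$ for which the sets $(E_i\setminus\{e_i\})\cup\{w_i\}$ form a feasible sequence. It is tree-definable: we restrict the $i$-th coordinate of $T$ to the elements that are related to all of $E_i\setminus\{e_i\}$, and we take the image under $S$. It omits $(e_1,\dots,e_n)$, and by minimality, it contains every $w$ such that $w_i=d_i$ for some $i$.

Some $d\in W$ is equal to $d_i$ for at least $n/|W|$ indices $i$. Fixing each other coordinate $j$ to $e_j$, we obtain a $\{d\}$-clause of arity at least $n/|W|$. Since no singleton is disjunctive, $n$ is bounded.
\end{proof}

\begin{lemma}\label{lem:simple}
Let $Q$ be a simple absorption-free sort with no disjunctive subset.
\begin{itemize}
\item[(a)] If $U$ is absorption-free and $S\subseteq U\times Q$ is definable and subdirect, then $S$ is either full or the graph of a function $U\to Q$.
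\item[(b)] Assume that $\bA$ is unobstructed, and let $T\subseteq Q^n$ be tree-definable and subdirect. Then, $T$ contains every tuple that agrees with some tuple of $T$ on each pair of coordinates.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), we first show that $S$ is full if $S^\dagger S$ is full. Suppose that some subset $E\subseteq Q$ has no common neighbor in $U$, and choose $E$ to be of least size. Then, $|E|\geq3$. Write $E=E_0\cup\{a,b\}$ with $|E_0|=|E|-2$, and let $U_0$ be the set of common neighbors of $E_0$. The symmetric relation $S^\dagger\Delta_{U_0}S$ relates $x$ and $y$ if and only if $E_0\cup\{x,y\}$ has a common neighbor. Its center therefore contains $E_0$ but not $a$. By Lemma \ref{lem:center}, this center absorbs $Q$, which is impossible. Hence, the center of $S$ is nonempty. It absorbs $U$, so it is equal to $U$, and $S$ is full.

In general, $G=S^\dagger S$ is reflexive and symmetric. If it is the identity, then $S$ is the graph of a function. Otherwise, $G^{2^j}$ is full for large $j$, because $Q$ is simple. Applying the first paragraph repeatedly with $U=Q$, we find that $G$ is full. Therefore, $S$ is full.

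For (b), each binary projection of $T$ is full or the graph of a bijection, by (a). We may discard any coordinate that is bijectively determined by another. So it suffices to show that $T$ is full if its binary projections are full. Suppose not. Project onto a minimal set of coordinates on which $T$ is not full, and fix all but three of them to their values in an omitted tuple. We obtain a tree-definable relation $T'\subsetneq Q^3$ with full binary projections.

Each slice of $T'$, obtained by fixing one coordinate, is subdirect, so it is full or the graph of a bijection. If one slice were full, then every slice in another direction would contain a whole line and would be full, and so $T'$ would be full. Thus, every slice is the graph of a bijection, and $T'$ is a Latin obstruction.
\end{proof}

\section{Clauses}
We show that the hypothesis on disjunctive subsets in Lemma \ref{lem:simple} holds automatically when $\bA$ is unobstructed. The difficulty is that a $D$-clause may omit very few tuples. Classically, one would intersect several clauses to obtain an exact disjunction, but we may only intersect binary relations.

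\begin{proposition}\label{prop:clauses}
If $\bA$ is unobstructed, then no absorption-free sort has a disjunctive subset.
\end{proposition}
\begin{proof}
Let $W$ be a counterexample of least size, let $D$ be a maximal disjunctive subset of $W$, and let $E=W\setminus D$. We construct a Boolean obstruction in three steps.

\emph{Step 1: Every tuple $(e_1,\dots,e_n)\in E^n$ is omitted by some $D$-clause.} For sufficiently large $k$ and each $e\in E$, every $D$-clause of arity $k$ omits a tuple in which $e$ occurs. Indeed, a $D$-clause that does not is a $(D\cup\{e\})$-clause, and $D$ is maximal. Take a $D$-clause of arity $nk$ and an omitted tuple, and divide the coordinates into $n$ blocks of size $k$. Fixing the coordinates outside the $i$-th block gives a $D$-clause of arity $k$. Thus, we may change the tuple within that block so that $e_i$ occurs there and the tuple is still omitted. We do this for $i=1,\dots,n$ in turn, and then we fix all of the coordinates except for one occurrence of $e_i$ in the $i$-th block for each $i$.

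It follows that $D$ is the intersection of the unary $D$-clauses and that $O=W^2\setminus E^2$ is the intersection of the binary $D$-clauses. Both are therefore definable.

\emph{Step 2: For each nonempty definable $B\subseteq E$ and each $n$, some $D$-clause of arity $n$ is disjoint from $B^n$.} It suffices to find such clauses for arbitrarily large $n$, since we may restrict coordinates to $B$ and project them away. We use induction on $|B|$, with Step 1 as the base case. Let $|B|\geq2$. If $B$ has a nonempty proper absorbing subset, let $C$ be such a subset. Otherwise, let $Q$ be a simple quotient of $B$, and let $C$ be one of its classes. By induction, there is a $D$-clause $T$ of any arity $n$ that is disjoint from $C^n$.

We claim that there are a set $M$ of coordinates, of size bounded independently of $n$, and nonempty definable sets $C_i\subseteq B$ for $i\in M$, such that no $t\in T\cap B^n$ satisfies $t_i\in C_i$ for all $i\in M$. If $C$ absorbs $B$, we take $C_i=C$ and a minimal such set $M$. Unless $M$ is empty, the projection of $T\cap B^n$ onto $M$ is $C$-essential, so $|M|$ is bounded. In the other case, $Q$ is absorption-free by Lemma \ref{lem:image}, and it has no disjunctive subset because $|Q|<|W|$. The image of $T\cap B^n$ in $Q^n$ omits $(C,\dots,C)$. If this image is not subdirect, then some coordinate omits some class, and one coordinate suffices. If it is subdirect, then two coordinates suffice by Lemma \ref{lem:simple}(b). This proves the claim.

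Now, restrict each coordinate $i\in M$ of $T$ to $C_i$, and project it away. The result is a $D$-clause of arity $n-|M|$ that is disjoint from $B^{n-|M|}$.

\emph{Step 3: There is a Boolean obstruction.} Since $D$ is definable and does not absorb $W$, there is a binary $D$-essential relation. Its intersection $S$ with $O$ is definable, is contained in $(D\times E)\cup(E\times D)$, and meets both parts. Hence, the domain $Y=W+S^\dagger$ of $S$ is the union of the nonempty definable sets
\[Y_0=D+S^\dagger\subseteq E,\qquad Y_1=Y\cap D.\]
For $(x,y)\in S$, we have $y\in D$ if and only if $x\in Y_0$. Thus, $SOS^\dagger=Y^2\setminus Y_1^2$. The intersection of this relation with $O$ is $(Y_0\times Y_1)\cup(Y_1\times Y_0)$, whose composite with itself is the equivalence relation with classes $Y_0$ and $Y_1$. So $\{Y_0,Y_1\}$ is a sort, on which the complement of $\{(Y_1,Y_1)\}$ is definable. By Step 2, there is a ternary $D$-clause that is disjoint from $Y_0^3$. Its restriction to $Y^3$ is $Y^3\setminus Y_0^3$. Therefore, $\{Y_0,Y_1\}$ is a Boolean obstruction.
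\end{proof}

\section{Consistency}\label{sec:consistency}
We show that local consistency produces classical solutions when $\bA$ is unobstructed, and we deduce the dichotomy. The Prague condition and the plan of shrinking a network in two ways are due to Barto and Kozik \cite{BK}. Lemmas \ref{lem:blocks} and \ref{lem:simple} take the place of their absorbing and pointing operations.

A \emph{network} $P$ on a finite set of nodes consists of a sort $P_x$ for each node $x$ and subdirect definable relations $P_{xy}\subseteq P_x\times P_y$ such that $P_{yx}=P_{xy}^\dagger$ and $P_{xx}$ is the identity. A \emph{subnetwork} is a network that is obtained by restricting these relations to nonempty definable subsets $P'_x\subseteq P_x$. A \emph{walk} is a sequence of nodes $\gamma=(x_0,\dots,x_l)$, and we put $P_\gamma=P_{x_0x_1}\cdots P_{x_{l-1}x_l}$. If $\gamma$ is closed at $x$, that is, if $x_0=x_l=x$, then we let $E_\gamma$ be the union of the relations $P_\delta$ over all closed walks $\delta$ at $x$ that only visit nodes of $\gamma$. It is an equivalence relation on $P_x$.

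\begin{definition}
A network is \emph{Prague} if, for each closed walk $\gamma$, we have $P_\gamma^k=E_\gamma$ for some $k\geq1$.
\end{definition}

\begin{lemma}\label{lem:prague}
Let $P$ be a network.
\begin{itemize}
\item[(a)] If $P_{xy}\subseteq P_{xz}P_{zy}$ for all $x$, $y$ and $z$, then $P$ is Prague.
\item[(b)] Assume that $P$ is Prague, that $\gamma$ is closed at $x$, and that $B+P_\gamma=B$. Then, $B+P_\delta=B$ for each closed walk $\delta$ at $x$ that only visits nodes of $\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), the relation of any walk from $y$ to $z$ contains $P_{yz}$. Hence, if $\gamma$ is closed at $x$, then $P_\gamma$ is reflexive and contains $P_{xy}P_{yx}$ for each node $y$ of $\gamma$. For a walk $\delta=(x,y_1,\dots,y_l,x)$ among these nodes, we find that $P_\delta\subseteq P_{xy_1}P_{y_1x}\cdots P_{xy_l}P_{y_lx}\subseteq P_\gamma^l$. So the powers of $P_\gamma$ increase to $E_\gamma$. For (b), we have $B+E_\gamma=B$, so $B$ is a union of classes of $E_\gamma$. The claim follows because $P_\delta$ is subdirect and is contained in $E_\gamma$.
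\end{proof}

\begin{proposition}\label{prop:shrink}
Assume that $\bA$ is unobstructed. Then, every Prague network with a sort of size at least two has a proper Prague subnetwork.
\end{proposition}
\begin{proof}
We begin with an observation. Let $\gamma$ be closed at $x$, let $P_\gamma^k=E_\gamma$, and let $(a,b)\in E_\gamma$. Regard the walk that repeats $\gamma$ a total of $mk$ times as a tree, namely as a path with lists $\{a\}$ and $\{b\}$ at its ends. Divide it into $m$ \emph{segments} of $k$ repetitions each.
\begin{itemize}
\item[$(*)$] If $P'$ is a subnetwork with $a,b\in P'_x$, then for each segment, some realization of this path lies in $P'$ outside the interior of that segment.
\end{itemize}
Indeed, by subdirectness, we can move within $P'$ forward from $a$ and backward from $b$ to the two ends of the segment. The elements that we reach are in the same class of $E_\gamma=P_\gamma^k$, so they can be joined in $P$.

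\emph{Case 1: Some sort $P_x$ is not absorption-free.} Consider the pairs $(x,B)$ such that $B$ is a nonempty proper absorbing subset of $P_x$. Draw an arrow from $(x,B)$ to $(y,B+P_{xy})$ whenever $B+P_{xy}\neq P_y$; the target is such a pair by Lemma \ref{lem:image}. Choose a strongly connected component that no arrow leaves. If it contains $(x,B)$ and $(x,B')$, then there are closed walks $\delta$ and $\delta'$ at $x$ with $B+P_\delta=B'$ and $B'+P_{\delta'}=B$. Lemma \ref{lem:prague}(b), applied to their concatenation, shows that $B=B'$.

Put $P'_x=B$ if $(x,B)$ is in the component, and put $P'_x=P_x$ if there is no such $B$. Each set $P'_x+P_{xy}$ is equal to $P'_y$ or to $P_y$, so $P'$ is a proper subnetwork. Furthermore, $P'_x$ absorbs $P_x$ for every $x$. Let $\gamma$ be closed at $x$, and let $(a,b)\in E_\gamma$ with $a,b\in P'_x$. We apply Lemma \ref{lem:blocks} to the path with $N$ segments, taking $V_i$ to be the $i$-th segment without its last vertex. Its hypothesis holds by $(*)$, so $(a,b)\in(P'_\gamma)^{Nk}$. Therefore, $P'$ is Prague.

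\emph{Case 2: Every sort $P_x$ is absorption-free.} Let $Q$ be a simple quotient of one of these sorts. By Lemma \ref{lem:image} and Proposition \ref{prop:clauses}, Lemma \ref{lem:simple} applies to $Q$. Choose a maximal set $X$ of nodes for which there are definable surjections $f_x\colon P_x\to Q$, for $x\in X$, such that
\begin{equation}\label{eq:colors}
f_x(a)=f_y(b)\qquad\text{for all }(a,b)\in P_{xy}
\end{equation}
whenever $x,y\in X$. This set is nonempty.

We claim that $f_x^{-1}(c)+P_{xy}=P_y$ for all $x\in X$, $y\notin X$ and $c\in Q$. Otherwise, the composite of $P_{yx}$ with $f_x$ is not full. By Lemma \ref{lem:simple}(a), it is the graph of a surjection $f_y$, and \eqref{eq:colors} holds for $x$ and $y$. Let $z\in X$. The walk $(y,x,z,x,y)$ maps each fiber of $f_y$ onto itself, and by Lemma \ref{lem:prague}(b), so does the walk $(y,z,x,y)$. Its last two steps satisfy \eqref{eq:colors}, so its first step does too. Hence, $y$ can be added to $X$, which is a contradiction.

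For $c\in Q$, put $P^c_x=f_x^{-1}(c)$ if $x\in X$, and put $P^c_x=P_x$ otherwise. By \eqref{eq:colors} and the claim, each $P^c$ is a proper subnetwork. We fix $c$, write $P'=P^c$, and verify the Prague condition for a closed walk $\gamma$ at $x$. If $\gamma$ stays in $X$, then a realization that starts in $P'$ stays in $P'$, and the condition is inherited from $P$.

Assume next that $x\notin X$, and let $(a,b)\in E_\gamma$. Consider the path with three segments. Let $T\subseteq Q^n$ be the tree-definable relation that records, for each realization, the values of the maps $f_y$ at all of the vertices whose node $y$ is in $X$. Each such vertex is interior to a segment, and any two of them avoid some segment. Applying $(*)$ to $P^d$, we find that any one or two coordinates of $T$ can take the common value $d$, for every $d\in Q$. Thus, $T$ is subdirect, and it contains $(c,\dots,c)$ by Lemma \ref{lem:simple}(b). We conclude that $(a,b)\in(P'_\gamma)^{3k}$.

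Finally, assume that $x\in X$ and that $\gamma=\gamma_1\gamma_2$, where $\gamma_1$ ends at a node outside $X$. The condition holds for $\gamma_2\gamma_1$ with some exponent $l$. For each closed walk $\delta$ at $x$ among the nodes of $\gamma$, subdirectness gives
\[P'_\delta\subseteq P'_{\gamma_1}\big((P'_{\gamma_1})^\dagger P'_\delta(P'_{\gamma_2})^\dagger\big)P'_{\gamma_2}\subseteq P'_{\gamma_1}(P'_{\gamma_2\gamma_1})^lP'_{\gamma_2}=(P'_\gamma)^{l+1}.\qedhere\]
\end{proof}

\begin{theorem}\label{thm:main}
Let $\bA$ be a template with constants. If $\bA$ has bounded width, then every instance that has a solution has a classical solution, and this can be decided in polynomial time. Otherwise, $\bA$ is hard.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:obstructed}, it suffices to show that an unobstructed template has bounded width and satisfies the first conclusion.

Given an instance, take a node of sort $A$ for each variable and a node of sort $R$ for each oracular constraint $R(x_1,\dots,x_k)$. Relate the latter to each $x_i$ by the $i$-th projection, retain the plain constraints, and relate each node to itself by the identity. Let $P_{xy}$ be the intersection of all of these relations from $x$ to $y$ and of the converses of those from $y$ to $x$; an empty intersection is full. Repeatedly replace $P_{xy}$ by $P_{xy}\cap P_{xz}P_{zy}$, and $P_{yx}$ by its converse, until nothing changes. Accept if no relation is empty. This takes polynomial time, and all of the relations remain definable.

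A solution on any Hilbert space provides a measurement $F^x$ for each node. We have $F^x\mathrel{P_{xy}}F^y$ at the start, and hence throughout by Lemma \ref{lem:calculus}. Thus, every instance with a solution is accepted.

Conversely, assume that the instance is accepted, and write $P_{xx}=\Delta_{P_x}$. The inclusions $P_{xy}\subseteq P_{xx}P_{xy}$ and $P_{xx}\subseteq P_{xy}P_{yx}$ show that $P$ is a network, and it is Prague by Lemma \ref{lem:prague}(a). Applying Proposition \ref{prop:shrink} repeatedly, we reach a subnetwork whose sorts are singletons. This is a classical solution.

Finally, let $r$ be the largest arity in $\bA$, and consider a family of partial solutions as in the definition of bounded width, with $k=3r$. Any three nodes involve at most $k$ variables. By induction, a pair of values that comes from a member of this family is never removed from $P_{xy}$. So the instance is accepted, and it has a classical solution. Therefore, $\bA$ has bounded width.
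\end{proof}

\section{Templates without constants}
We show that Theorem \ref{thm:main} fails for arbitrary templates. The idea is to guard a hard template by an instance, in such a way that a solution of the guard lets the players ignore the hard template altogether.

Let $\bB$ be the template on $\{0,1\}$ that consists of the two singletons and the oracular relation $\{(1,0,0),(0,1,0),(0,0,1)\}$. Its classical problem is NP-complete. It has unbounded width, as we saw in the proof of Proposition \ref{prop:obstructed}, so it is hard by Theorem \ref{thm:main}.

Let $X$ be an instance of $\Lin_2$ with variables $x_1,\dots,x_m$, where $m\geq1$. The domain of the template $\bA_X$ is the disjoint union of \emph{layers} $A_0,\dots,A_m$, each a copy of $\{0,1,*\}$. Its relations, all oracular, are the following:
\begin{itemize}
\item[(1)] for each relation $R$ of $\bB$, the relation $R\cup\{(*,\dots,*)\}$ on $A_0$;
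\item[(2)] for each constraint $R(x_{i_1},\dots,x_{i_k})$ of $X$, the relation $R\cup\{(*,\dots,*)\}$ in $A_{i_1}\times\dots\times A_{i_k}$;
\item[(3)] for each $i\geq1$, the set of pairs in $A_0\times A_i$ with exactly one entry $*$.
\end{itemize}

\begin{lemma}\label{lem:guard}
Let $X$ be as above.
\begin{itemize}
\item[(a)] If $X$ has a finite-dimensional solution, then every instance of $\bA_X$ that has a solution has a finite-dimensional solution, and this can be decided in polynomial time.
\item[(b)] If $X$ has no solution, then $\bA_X$ is hard.
\item[(c)] If $X$ has no classical solution, then $\bA_X$ has unbounded width, and its classical problem is NP-complete.
\end{itemize}
\end{lemma}
\begin{proof}
Each constraint confines each of its variables to one layer. If some variable is confined to two different layers, then there is no solution. Otherwise, under the hypothesis of (a), we give each variable in layer $i\geq1$ the measurement of $x_i$, and we give every other variable the constant value $*\in A_0$. This is a finite-dimensional solution, which proves (a).

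Given a nonempty instance $Y$ of $\bB$, write it using the relations (1), add a copy of $X$ using the relations (2), and join each variable $y$ of $Y$ to each $x_i$ by (3). A solution of $Y$ extends to this instance, with each $x_i$ equal to $*$. Conversely, in any solution, the projections $F^y_*$ and $1-F^{x_i}_*$ are all equal to a single projection $\Pi$, which therefore commutes with every measurement. If $\Pi\neq0$, then its range carries a solution of $X$. If $\Pi=0$, then we have a solution of $Y$. This proves (b).

The same reduction in dimension one proves NP-completeness in (c). It also gives a pp-definition of $\{0,1\}\subseteq A_0$. Hence, $\bA_X$ pp-constructs $\bB$, and it has unbounded width by Theorem \ref{thm:classical}.
\end{proof}

\begin{theorem}
There is a template of unbounded width whose classical problem is NP-complete and whose entangled problem is in P in every model. Moreover, the set of templates whose entangled problem is in P in every model and the set of hard templates are effectively inseparable.
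\end{theorem}
\begin{proof}
The magic square \cite{Mermin} is a system of equations modulo $2$ that has a four-dimensional solution and no classical solution. We write it as an instance $X$ of $\Lin_2$, replacing each equation $x+y+z=1$ by $x+y=u$, $u+z=v$ and $v=1$. The first claim follows from Lemma \ref{lem:guard}(a) and (c). The second follows from Lemma \ref{lem:guard}(a) and (b) and Theorem \ref{thm:linear}, because $X\mapsto\bA_X$ is computable.
\end{proof}

\appendix

\section{Linear equations}
We prove that $\Lin_p$ is hard, as Proposition \ref{prop:reduction} requires. For $p=2$, undecidability is due to Slofstra \cite{Slofstra}. For odd $p$, systems with finite-dimensional solutions and no classical solutions were found in \cite{Ciardo2,DDZ,Frembs}, but undecidability is left open in \cite{Ciardo2}, so we give a proof that covers every prime. The group $\Gamma$ below is modeled on the structure group of an orthomodular lattice \cite{Rump,Dietzel}.

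We use two published theorems. The first is due to Gurevich and Lewis \cite{GL}. Consider the finite semigroup presentations together with two words $u$ and $v$. The set of those for which $u\neq v$ in some finite quotient and the set of those for which $u=v$ in the presented semigroup are effectively inseparable.

The second concerns the Steinberg group $\St_n(\Lambda)$ of a unital ring $\Lambda$. It has generators $x_{ij}(\lambda)$, for $i\neq j$ and $\lambda\in\Lambda$, and relations
\begin{gather*}
x_{ij}(\lambda)x_{ij}(\mu)=x_{ij}(\lambda+\mu),\\
[x_{ij}(\lambda),x_{kl}(\mu)]=1\quad(j\neq k,\ i\neq l),\qquad[x_{ij}(\lambda),x_{jk}(\mu)]=x_{ik}(\lambda\mu)\quad(i\neq k),
\end{gather*}
where $[a,b]=aba^{-1}b^{-1}$. Krsti\'c and McCool proved that it is finitely presented if $n\geq4$ and $\Lambda$ is finitely presented \cite[Theorem 3]{KM}. We may take the generators to be the $x_{ij}(\lambda)$ such that $\lambda$ is $1$ or a generator of $\Lambda$, and the relations above then compute a word for any $x_{ij}(\lambda)$. They also show that, for a normal subgroup $K$, the set $\{\lambda:x_{ij}(\lambda)\in K\}$ is a two-sided ideal that does not depend on $i$ and $j$. We call it the \emph{level} of $K$.

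Fix a prime $p$, a finite prime field $\FF$ with an element $\omega$ of multiplicative order $p$, and the free algebra $R=\FF\langle X_1,X_2,X_3\rangle$. For a finite set $\Sigma\subseteq R$, let $R_\Sigma$ be the quotient of $R$ by the ideal that $\Sigma$ generates.

\begin{lemma}\label{lem:rings}
The set of those $\Sigma$ for which $R_\Sigma$ has a nonzero finite quotient and the set of those for which $R_\Sigma=0$ are effectively inseparable.
\end{lemma}
\begin{proof}
If $B$ is a finitely presented $\FF$-algebra with generators $b_1,\dots,b_k$, then $M_k(B)$ is generated by the matrix unit $E_{11}$, a cyclic permutation matrix, and $\mathrm{diag}(b_1,\dots,b_k)$. By Tietze transformations, we can thus compute a presentation $M_k(B)\cong R_\Sigma$. We apply this to the unital algebra of a presented semigroup, and we let $b\in R$ represent $u-v$ times the identity matrix. In the first case of Gurevich and Lewis, $b$ survives in a finite quotient $\bar R$ of $R_\Sigma$. In the second case, $b=0$ in $R_\Sigma$.

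Let $G$ be the quotient of $\St_4(R)$ by the relations $x_{12}(\sigma)=1$, for $\sigma\in\Sigma$, and let $w=x_{12}(b)$. We can compute a finite presentation of $G$ from a fixed one of $\St_4(R)$. In the first case, $w$ survives in the finite group $\GL_4(\bar R)$. In the second case, $b$ is in the level of the kernel, so $w=1$.

Now, freely adjoin generators $s,t,s',t'$ to the group algebra $\FF[G]$, subject to the relation $s(w-1)t+s'(w-1)t'=1$. In the second case, this algebra is zero. In the first case, $w$ permutes the basis of the regular representation of $\GL_4(\bar R)$ over $\FF$ without fixed points, so the rank of $w-1$ is at least half of the dimension. The relation can then be solved by matrices, and we obtain a nonzero finite quotient. Passing to a matrix algebra once more, we return to three generators.
\end{proof}

Let $n=3p$. Let $\Gamma$ be the group with a generator $[e]$ for each idempotent $e\in M_n(R)$ and with the relations
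\[[e]^p=1,\qquad[e][f]=[e+f]\quad\text{whenever }ef=fe=0.\]
Then, $[e]$ and $[f]$ commute if $ef=fe=0$, and hence also if $ef=fe=f$. The group $\GL_n(R)$ acts on $\Gamma$ by conjugating idempotents. Put
\[J=[1],\qquad h_i=[E_{ii}],\qquad e_{ij}(r)=E_{ii}+rE_{ij},\qquad y_{ij}(r)=[e_{ij}(r)]h_i^{-1}.\]
Let $\Lambda=R[t]/(\Phi)$, where $t$ is central and $\Phi=1+t+\dots+t^{p-1}$. This ring is finitely presented, and $t-1$ is invertible in it because $\Phi(1)=p$ is nonzero in $\FF$.

\begin{lemma}\label{lem:steinberg}
There is a homomorphism $\varphi\colon\St_n(\Lambda)\to\Gamma$ such that $\varphi(x_{ij}((t-1)r))=y_{ij}(r)$ for all $r\in R$. The normal closure of its image contains $J$.
\end{lemma}
\begin{proof}
The element $y_{ij}(r)$ commutes with $h_ih_j$ and with $h_k$ for $k\neq i,j$. It commutes with $[e_{kl}(s)]$ and with $y_{kl}(s)$ if $k\neq i,j$ and $l\neq i$, because the idempotents involved are orthogonal.

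Let $i$, $j$ and $k$ be distinct, let $e=E_{ii}+rE_{ij}+sE_{ik}$, and write $y(r,s)=[e]h_i^{-1}$. The idempotent $g=E_{jj}-rE_{ij}$ is orthogonal to $e$ and to $e_{ij}(r)$, so $[e][g]=[e_{ik}(s)]h_j$ and $[e_{ij}(r)][g]=h_ih_j$. Therefore,
\begin{equation}\label{eq:row}
y(r,s)=y(0,s)\,y(r,0)=y_{ik}(s)\,y_{ij}(r).
\end{equation}
Exchanging $j$ and $k$, we see that the two factors commute. Acting by $1-r'E_{kj}$ on \eqref{eq:row} with $s=1$, we obtain $y(r+r',1)=y(r',1)y(r,0)$. We expand both sides by \eqref{eq:row} and find that $y_{ij}$ is additive.

Let $f=e_{jk}(s)$. The idempotent $E_{ii}+f$ acts as a two-sided identity on $E_{ii}$ and on $E_{ii}+rE_{ij}+rsE_{ik}$. So $[E_{ii}+f]=y_{jk}(s)h_ih_j$ commutes with $y(r,rs)=y_{ij}(r)y_{ik}(rs)$. By the first paragraph, this says that
\begin{equation}\label{eq:conj}
y_{jk}(s)\,y_{ij}(r)\,y_{jk}(s)^{-1}\cdot h_iy_{ik}(rs)h_i^{-1}=y_{ij}(r)\,y_{ik}(rs).
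\end{equation}

Put $y^a_{ij}(r)=h_i^ay_{ij}(r)h_i^{-a}$, and let $Y_{ij}$ be the group generated by these elements. Conjugation by $\prod_mh_m^{a_m}$ maps $y_{ij}(r)$ to $y_{ij}^{a_i-a_j}(r)$, and the exponents of two different unordered pairs of indices can be prescribed independently. Hence, $Y_{ij}$ commutes with $Y_{kl}$ whenever $(i,j)\neq(k,l)$, $j\neq k$ and $i\neq l$. In the same way, \eqref{eq:conj} yields
\begin{equation}\label{eq:comm}
[y^a_{ij}(r),y^b_{jk}(s)]=y_{ik}^{a+b+1}(rs)\,y_{ik}^{a+b}(rs)^{-1}.
\end{equation}
The left side commutes with $Y_{ik}$. So $Y_{ik}$ is generated by its center and by the elements $y_{ik}(r)$, which commute with each other. It is therefore abelian.

We now have additive maps $z_{ij}\colon R[t]\to Y_{ij}$ with $z_{ij}(rt^a)=y^a_{ij}(r)$. The relations $(y_{ij}(r)h_i)^p=1=h_i^p$ give $z_{ij}(r\Phi)=1$, and conjugating by powers of $h_i$, we see that $z_{ij}$ factors through $\Lambda$. Since $Y_{ik}$ commutes with $Y_{ij}$ and $Y_{jk}$, the commutator in \eqref{eq:comm} is additive in each argument, so $[z_{ij}(\lambda),z_{jk}(\mu)]=z_{ik}((t-1)\lambda\mu)$. Thus, $\varphi(x_{ij}(\lambda))=z_{ij}((t-1)^{-1}\lambda)$ respects the Steinberg relations.

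Let $K$ be the normal closure of the image of $\varphi$. Considering levels, we see that $K$ is the normal closure of $y_{34}(1)$. It is therefore invariant under the copy of $\GL_2(R)$ on the first two coordinates. Modulo $K$, we have
\[[E_{11}+rE_{12}]\equiv h_1,\qquad[E_{11}-rE_{21}]=h_1h_2[e_{21}(r)]^{-1}\equiv h_1.\]
In other words, $[uE_{11}u^{-1}]\equiv[E_{11}]$ for each elementary matrix $u\in\GL_2(R)$. By invariance, the same holds for each product of elementary matrices. One such product conjugates $E_{11}$ to $E_{22}$, so $h_2\equiv h_1$. Similarly, $h_i\equiv h_1$ for all $i$, and $J=h_1\cdots h_n\equiv h_1^{3p}=1$.
\end{proof}

\begin{theorem}\label{thm:linear}
The template $\Lin_p$ is hard.
\end{theorem}
\begin{proof}
For a finite set $I$ of idempotents that contains $1$, let $\Gamma_I$ be presented by those generators and relations of $\Gamma$ that involve only $I$. Then, $\Gamma$ is the direct limit of the groups $\Gamma_I$. Since $\St_n(\Lambda)$ is finitely presented, $\varphi$ lifts to a homomorphism $\varphi_0\colon\St_n(\Lambda)\to\Gamma_{I_0}$ for some $I_0$. Enlarging $I_0$, we may assume that $J$ is in the normal closure of the image of $\varphi_0$. We fix these finite data.

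Given $\Sigma$, we search for a finite set $I\supseteq I_0$ that contains $E_{11}$ and the $e_{12}(\sigma)$, together with derivations in $\Gamma_I$ of the equations $\varphi_0(x_{12}((t-1)\sigma))=y_{12}(\sigma)$, for $\sigma\in\Sigma$. The search ends because these equations hold in $\Gamma$. Let $X_\Sigma$ be the instance with a variable $v_e$ for each $e\in I$ and with the constraints
\[v_e+v_f=v_{e+f},\qquad v_1=1,\qquad v_{e_{12}(\sigma)}=v_{E_{11}},\]
where $e$ and $f$ are orthogonal, $e,f,e+f\in I$, and $\sigma\in\Sigma$. Let $\zeta=\exp(2\pi i/p)$, and identify a measurement $F$ with the unitary $\sum_a\zeta^aF_a$. A solution of $X_\Sigma$ is then the same as a unitary representation of $\Gamma_I$ that maps $J$ to $\zeta$ and each $y_{12}(\sigma)$ to $1$.

Assume that $R_\Sigma=0$, and suppose that there is such a representation. The kernel of its composite with $\varphi_0$ has a level that contains $(t-1)\Sigma$, and so this level is $\Lambda$. The composite is then trivial, and $J$ is mapped to $1$, which is a contradiction. Hence, $X_\Sigma$ has no solution.

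Assume that $R_\Sigma$ has a nonzero finite quotient $\bar R$. Then, $[e]\mapsto1+(\omega-1)\bar e$ defines a homomorphism from $\Gamma_I$ to the finite group $\GL_n(\bar R)$. It maps each $y_{12}(\sigma)$ to $1$, and it maps $J$ to the central element $\omega$, which has order $p$. The $\zeta$-eigenspace of $\omega$ in the complex regular representation of this group is nonzero and invariant, so $X_\Sigma$ has a finite-dimensional solution. The theorem now follows from Lemma \ref{lem:rings}.
\end{proof}

\end{document}
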